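# The localization dichotomy for interacting insulators in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider gapped ground states of charge-conserving lattice Hamiltonians in two dimensions, with interactions of any strength and no periodicity. The role of a Wannier basis is taken by a family of localized, commuting, integer-valued charges with sharp values in the state. We prove that, after adding an atomic insulator, such a family exists if and only if the Hall conductance vanishes and an inserted flux quantum is a local excitation. In that case a local, charge-conserving evolution removes all on-site charge fluctuations. The condition on flux quanta is automatic for invertible states. It follows that the Hall conductance is a complete invariant of two-dimensional phases protected by $U(1)$ symmetry.

## 1. Introduction: charge, localization and topology

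Since Kohn's work [Ko], an insulator has been pictured as a state in which charge is localized. For independent electrons the picture is made exact by localized Wannier functions, and Thouless [Th] observed that a Hall current is incompatible with them.

Monaco, Panati, Pisante and Teufel [MPPT], building on [Pa], proved a dichotomy for periodic systems. Either the Chern numbers vanish and exponentially localized Wannier functions exist, or no Wannier basis has a finite second moment. The non-periodic problem was taken up in [MMP, LS]. Bols [Bo] recently proved that on $\mathbb Z^2$ an exponentially localized basis exists exactly when the Chern number vanishes.

These results concern a one-body projector, whereas the Hall conductance makes sense for interacting systems. We show that the dichotomy survives interactions. What remains of a Wannier basis is its occupation numbers: one operator for each site, localized there, with integer spectrum. These operators commute, add up to the total charge, and have sharp values in the ground state. We call such a family a system of *Wannier charges*. For invertible states, the usual model of insulators without anyons, the result is the following.

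**Many-body localization dichotomy.** *For an invertible, gapped, charge-conserving ground state on $\mathbb Z^2$, the following are equivalent, if one may add an atomic insulator:*

* (a) **Algebraic localization:** *the charge splits into commuting pieces with sharp values and tails $O(r^{-10})$.*
* (b) **Rapid localization:** *there are Wannier charges whose tails decay faster than every power.*
* (c) **Frozen charge:** *a local, charge-conserving evolution takes the state to one in which every site has a sharp charge.*
* (d) **No Hall current:** *the Hall conductance is zero.*

For general gapped states, (b) and (c) are equivalent to (d) together with the locality of Laughlin's flux insertion [La].

It is well understood that the Hall conductance is an obstruction. It is quantized and constant in a phase [HM, BBDF, KS], vanishes for commuting projector models [KF], and obstructs gauging [AKY]. Our main contribution is the converse, (d) $\Rightarrow$ (c).

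This converse also settles a classification question. Short-range entangled phases with $U(1)$ symmetry are predicted to be classified by the Hall conductance [CGLW, LV], and Theorem 3.3 shows that it does separate them. Completeness of such invariants is known in one dimension [KSY]. In two dimensions, indices for finite groups were constructed in [Og, So], and completeness was proved for states with a symmetric entangler [BDDC]. To our knowledge the $U(1)$ case was open.

The proof has two parts. First we couple the state to a gauge field on a lattice of large spacing $\ell$. If the Hall conductance vanishes, the resulting vectors can be chosen periodic and gauge covariant, up to errors $O(\ell^{-\infty})$. We realize the gauge field by finite reservoirs of charge, so that Gauss's law says that the charge in each cell is almost sharp. Second, a Newton iteration, which needs only the gap, makes it exactly sharp.

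We use quasi-adiabatic dressing and flux insertion as developed in [HW, HM, BBDF, KS]. Gauging a state with ancillas is a familiar idea, see [H+] and, for anomaly-free finite symmetries of chains, [SS].

Unlike [MPPT], we obtain rapid rather than exponential decay, and we do not claim that the exponent in (a) is optimal.

Section 2 states the general results and Section 3 applies them to invertible states. Section 4 reduces the construction to an approximate one. Sections 5 to 7 contain the remaining proofs, and Appendix A the locality estimate used throughout.

## 2. Assumptions and general results

### 2.1. Insulators and phases

Each site $x\in\mathbb Z^2$ carries a space $\mathrm{Fock}(\mathbb C^{n_x})\otimes\mathbb C^{d_x}$ of bounded dimension, graded by fermion parity. It also carries an even charge $Q_x=Q_x^*$ with integer spectrum and bounded norm. In a *spin system* $n_x=0$. In an *electron system* $d_x=1$ and $Q_x$ is the particle number.

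Let $\mathcal A$ be the quasi-local algebra, $\mathcal A_X$ the subalgebra of a region $X$, and $\mathbb E_X$ the tracial conditional expectation onto it. Balls $B_r(x)$ refer to the sup norm. For bounded real $f$ put $Q(f)=\sum_xf(x)Q_x$ and $\gamma_f=\operatorname{Ad}e^{iQ(f)}$. An operator is *neutral* if it is even and fixed by $\gamma_t$ for constant $t$. All states are even, and those invariant under every $\gamma_t$ are *symmetric*.

We write $O(r^{-p})$ for a bound $C(1+r)^{-p}$, and $O(r^{-\infty})$ if this holds for all $p$. An operator $O$ is *localized at $x$* if $\|O-\mathbb E_{B_r(x)}O\|=O(r^{-\infty})$. For families of operators, these bounds and the norms are understood to be uniform.

An *interaction* is a family of even self-adjoint $G_x$, each localized at $x$. An *evolution* is the automorphism generated in unit time by a piecewise continuous family of interactions. Both are called *symmetric* if all terms are neutral. Exponentials of interactions stand for the automorphisms they generate.

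**Assumption 2.1.** The state $\omega$ is pure and symmetric, and there are a symmetric interaction $(h_x)$ and $\Delta\in(0,1]$ such that, for local $O$,
$$\sum_x\omega(O^*[h_x,O])\ge\Delta\big(\omega(O^*O)-|\omega(O)|^2\big).\tag{2.1}$$
We then call $\omega$ an *insulator*. Its GNS vector is $\Omega$ and its dynamics is $\tau_t$.

A state is *atomic* if it is a product of on-site vectors of definite charge and parity. It is *frozen* if every $Q_x$ has a sharp value. We write $\omega\sim\omega'$ if the two states are related by an evolution after stacking each with an atomic state, and $\omega\sim_Q\omega'$ if the evolution can be chosen symmetric. A state is *short-range entangled* if it is $\sim$ an atomic state. It is *invertible* if $\omega\otimes\omega'$ is short-range entangled for some $\omega'$.

### 2.2. Dressed charges, Hall conductance and flux quanta

**Definition 2.2.** A *dressing* of $\omega$ is a family of neutral self-adjoint operators $J_{xy}$ such that
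$$\|J_{xy}\|=O(|x-y|^{-\infty}),\qquad\|J_{xy}-\mathbb E_{B_r(x)}J_{xy}\|=O(r^{-\infty}),\qquad\sum_yJ_{xy}=0,$$
and $\Omega$ is an eigenvector of every $K_y=Q_y-\sum_xJ_{xy}$. An *algebraic dressing* is defined with the exponent $10$ in place of $\infty$. The $K_y$ of a dressing are *Wannier charges* if they commute and have integer spectrum.

For independent electrons, suppose that the occupied and the empty spaces both have rapidly decaying Wannier bases. Let $\Pi_y$ project onto the basis functions centred at $y$, and $\chi_y$ onto the site $y$. Then $J_{xy}=\frac12d\Gamma(\{\chi_x,\chi_y-\Pi_y\})$ gives the Wannier charges $K_y=d\Gamma(\Pi_y)$.

Every insulator has a dressing. Fix a Schwartz function $w\ge0$ with $w(0)>0$, $\int w=1$ and $\operatorname{supp}\hat w\subset(-\Delta,\Delta)$. Put
$$\widetilde O=\int w(t)\tau_t(O)\,dt,\qquad\mathcal I(O)=-\int w(t)\int_0^t\tau_s(O)\,ds\,dt.$$
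Both maps preserve localization, by Lemma A.1, and
$$\widetilde O\,\Omega=\omega(O)\Omega,\qquad O-\widetilde O=\sum_x\mathcal I(i[h_x,O]).\tag{2.2}$$
Hence $J_{xy}=\mathcal I(i[h_x,Q_y])$ is a dressing. Its $K_y$ need not commute.

Given a dressing and a bounded real $f$, put
$$J_x(f)=\sum_yf(y)J_{xy},\qquad J(f)=\sum_xJ_x(f),\qquad K(f)=Q(f)-J(f).$$
If $f$ is constant on $B_r(x)$, then $\|J_x(f)\|=O(r^{-\infty})$. If $f$ is finitely supported, then $K(f)\Omega=\kappa(f)\Omega$ with $\kappa$ linear. In general $K(f)$ is an interaction that *preserves* $\omega$, meaning $\omega([K(f),O])=0$ for localized $O$.

For a point $c$ of the dual lattice, let $\theta_c$ and $\theta_c'$ be the indicators of the half-planes above $c$ and to the right of $c$. The *Hall conductance*, in units of $e^2/h$ and up to a sign convention, is given by the quasi-adiabatic form of Kubo's formula:
$$\sigma(\omega)=2\pi i\sum_{x,y}\omega\big([J_x(\theta'_c),J_y(\theta_c)]\big).\tag{2.3}$$
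Flux $b$ is inserted at $c$ by the automorphisms $F_{c,b}$ with $F_{c,0}=\mathrm{id}$ and
$$\partial_bF_{c,b}(O)=i\sum_{x_1>c_1}\big[\gamma_{b\theta_c}(J_x(\theta_c)),F_{c,b}(O)\big].\tag{2.4}$$
The generator is $2\pi$-periodic, so $F_{c,b+2\pi}=F_{c,b}F_{c,2\pi}$. Put $\omega_c=\omega\circ F_{c,2\pi}^{-1}$.

**Definition 2.3.** The insulator $\omega$ has *local flux quanta* if, uniformly in $c$,
$$\big\|(\omega_c-\omega)|_{\mathcal A_{\mathbb Z^2\setminus B_r(c)}}\big\|=O(r^{-\infty}).$$

Physically, the flux quantum is not an anyon that a distant loop could detect. Section 5 shows that neither this property nor $\sigma$ depends on the choices made.

### 2.3. Main results

**Theorem 2.4.** *Let $\omega$ be an insulator and $\omega_{\rm at}$ an atomic state.*

1. *If $\omega\otimes\omega_{\rm at}$ has an algebraic dressing with commuting $K_y$, then $\sigma(\omega)=0$.*
2. *If $\omega\otimes\omega_{\rm at}$ has Wannier charges, then $\omega$ also has local flux quanta.*

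**Theorem 2.5.** *Let $\omega$ be an insulator with $\sigma(\omega)=0$ and local flux quanta. Then there are an atomic state $\omega_{\rm at}$ and a symmetric evolution $\alpha$ such that $(\omega\otimes\omega_{\rm at})\circ\alpha$ is frozen. The operators $\alpha(Q_y)$ are Wannier charges for $\omega\otimes\omega_{\rm at}$. The state $\omega_{\rm at}$ may be taken on a spin system or on an electron system, as desired.*

Together, the two theorems characterize the insulators that admit Wannier charges.

## 3. Application to invertible insulators

The first step is essentially contained in [KS]. We prove it in the form needed here.

**Proposition 3.1.** *An invertible insulator has local flux quanta.*

*Proof.* Let $(\omega\otimes\omega')\circ\alpha=\omega_0$ be atomic, with on-site rank-one projections $p_x$. Put $\nu=(\omega_c\otimes\omega')\circ\alpha$. By Lemmas 5.2(1) and A.1, $\nu(1-p_x)=O(|x-c|^{-\infty})$. Summing over $x$ shows that $\nu$ and $\omega_0$ differ by $O(r^{-\infty})$ in norm outside $B_r(c)$.

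Let $O$ be even, of norm one and supported outside $B_{2r}(c)$. By Lemma A.1, $\alpha^{-1}(O)$ commutes up to $O(r^{-\infty})$ with every unitary of $\mathcal A_{B_r(c)}$. Averaging over these unitaries gives a nearby even operator supported outside $B_r(c)$. Hence $|\omega_c(O)-\omega(O)|=O(r^{-\infty})$. ∎

**Theorem 3.2 (Localization dichotomy).** *For an invertible insulator $\omega$ the following are equivalent:*

* (a) *some stack $\omega\otimes\omega_{\rm at}$ has an algebraic dressing with commuting $K_y$;*
* (b) *some stack $\omega\otimes\omega_{\rm at}$ has Wannier charges;*
* (c) *$\omega\sim_Q\rho$ for a frozen state $\rho$;*
* (d) *$\sigma(\omega)=0$.*

*Proof.* Theorem 2.4 gives (a) $\Rightarrow$ (d). Proposition 3.1 and Theorem 2.5 give (d) $\Rightarrow$ (c). A frozen state has the dressing $J=0$, so Lemma 5.1(2) gives (c) $\Rightarrow$ (b). Finally, (b) $\Rightarrow$ (a) is trivial. ∎

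In the next theorem the added atomic states may contain uncharged modes, including fermionic ones when the system is fermionic.

**Theorem 3.3 (Completeness of the Hall conductance).** *For invertible insulators $\omega_1,\omega_2$,*
$$\omega_1\sim_Q\omega_2\iff\omega_1\sim\omega_2\ \text{ and }\ \sigma(\omega_1)=\sigma(\omega_2).$$
*In particular, two short-range entangled insulators are in the same symmetric phase exactly when their Hall conductances agree.*

*Proof.* Lemma 5.1(2) gives the forward implication. For the converse, let $\rho^0$ denote the state $\rho$ on a copy of its system with all charges set to zero. Clearly $\rho_1\sim\rho_2$ implies $\rho_1^0\sim_Q\rho_2^0$.

If $\rho$ is frozen, then $\rho\sim_Q\rho^0$. Indeed, let $V_x$ be the eigenspace of $Q_x$ that supports $\rho$. Add an uncharged copy of the site, prepared in a vector of definite parity in the copy $V_x^0$. Apply the graded swap on $V_x\otimes V_x^0$ and the identity on its complement. This unitary is neutral, and it leaves the original system atomic and the copy in the state $\rho^0$.

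By Theorem 3.2, every invertible insulator with $\sigma=0$ therefore satisfies $\omega\sim_Q\omega^0$. The mirror image $\bar\omega$ of $\omega_1$ is an invertible insulator with Hall conductance $-\sigma(\omega_1)$. Thus
$$\omega_1\otimes\bar\omega\sim_Q(\omega_1\otimes\bar\omega)^0\sim_Q(\omega_2\otimes\bar\omega)^0\sim_Q\omega_2\otimes\bar\omega.$$
Let $\nu$ be an inverse of $\omega_1\otimes\bar\omega$. Then $\bar\omega\otimes\omega_1\otimes\nu^0$ is $\sim_Q$ an atomic state. Stacking the displayed relation with $\omega_1\otimes\nu^0$ gives $\omega_1\sim_Q\omega_2$. ∎

## 4. Reduction of the problem

Partition $\mathbb Z^2$ into square *cells* of side $2\ell$. We show that it suffices to fix the charges of the cells approximately.

**Proposition 4.1.** *Let $\omega$ be an insulator. Suppose that for each large $\ell$ we are given an atomic state $\omega_\ell$, a symmetric evolution $\beta_\ell$ of the stacked system, and a neutral projection $P_A\in\mathcal A_A$ for every cell $A$. Assume that the generator of $\beta_\ell$ satisfies (A.1) with $\rho_0=C\ell$ and constants independent of $\ell$, and that*
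$$\sup_A\,(\omega\otimes\omega_\ell)\big(\beta_\ell(1-P_A)\big)=O(\ell^{-\infty}).$$
*Then, for large $\ell$, there is a symmetric evolution $\alpha$ with $(\omega\otimes\omega_\ell)(\alpha(P_A))=1$ for all $A$.*

*Proof.* Give each added site the Hamiltonian $1-p_x$, where $p_x$ projects onto its vector. Then $\omega\otimes\omega_\ell$ is an insulator with constants independent of $\ell$.

Let $r\ge\ell^9$, and let $\beta$ be a circuit of neutral gates such that $\beta^{\pm1}$ enlarge supports by at most $r$. In this proof $\Omega$ is the GNS vector of $(\omega\otimes\omega_\ell)\circ\beta_\ell\beta$. Likewise, $\tau_t$ and $\widetilde O$ refer to the dynamics conjugated by $\beta_\ell\beta$, which has the same gap.

By Lemma A.1 there is a decreasing function $T(R)=O(R^{-\infty})$, independent of $\ell$ and $\beta$, with the following property. If $\|O\|\le1$ and $O$ is supported in a ball of radius $R\ge r$, then $\widetilde O$ is within $T(R)$ of its conditional expectation on the concentric ball of radius $6R$. The same lemma gives $\|\tau_t(O)-O\|\le CR^2|t|$.

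Suppose that $\|(1-P_A)\Omega\|\le\varepsilon$ for all $A$, and that $T(r)\le\varepsilon^4$. Put $\delta=Cr\varepsilon$ and $\eta=r^2\varepsilon^{2/3}$, and assume $\eta\le1$. We improve $\varepsilon$ to $C\eta^2$.

*Step 1: a rare event is created by a small operator.* Let $q$ be a neutral projection supported in a ball of radius $R\in[r,Cr]$, with $\|q\Omega\|\le\delta$. We claim that there is a neutral $X$, supported in the concentric ball of radius $6R$, such that
$$\|X\|\le C\eta,\qquad\|X\Omega-q\Omega\|+\|X^*\Omega\|\le C\eta^2.\tag{4.1}$$
Since $\tilde q\ge0$, we may define $S=(1+\tilde q/\delta^2)^{-1}$. Let $v$ be a unit vector and $y=\|qSv\|$. The function $t\mapsto\|\tau_t(q)Sv\|$ is $Cr^2$-Lipschitz and $w(0)>0$, so
$$\delta^2\ge\langle Sv,\tilde qSv\rangle=\int w(t)\|\tau_t(q)Sv\|^2dt\ge C^{-1}y^3r^{-2}.$$
Hence $\|qS\|\le C(r\delta)^{2/3}\le C\eta$.

Put $X_0=(1+\|q\Omega\|^2/\delta^2)\,qS$. By (2.2), $X_0\Omega=q\Omega$. Also $\|X_0^*\Omega\|\le2\|Sq\|\,\|q\Omega\|\le C\eta^2$. Obtain $X$ from $X_0$ by replacing $\tilde q$ with its conditional expectation. By the resolvent identity this costs at most $2T(r)/\delta^2\le C\varepsilon^2$, which proves (4.1).

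*Step 2: one correction.* Group the cells into squares $B$ of side about $r$, ordered lexicographically, and let $d(B,B')$ be the distance between their indices. Put $q_B=1-\prod_{A\subset B}P_A$, so that $\|q_B\Omega\|\le\delta$.

For a suitable constant $D$, the operator $X$ associated with $q_{B'}$ commutes with $q_B$ whenever $d(B,B')>D$. For such pairs,
$$\|q_Bq_{B'}\Omega\|\le\|Xq_B\Omega\|+C\eta^2\le C\eta^2.\tag{4.2}$$
Now apply Step 1 to the projections
$$o_B=q_B\prod_{B'<B,\ d(B,B')\le D}(1-q_{B'}),$$
obtaining operators $X_B$. Arrange the gates $\exp(X_B^*-X_B)$ in a bounded number of layers, with disjoint supports in each layer. This circuit has range $Cr$.

Fix $B_0$. In the new state, the expectation of $q_{B_0}$ is $\|q_{B_0}U\Omega\|^2$. Here $U$ is the product of the gates with $d(B,B_0)\le D'$, for a constant $D'\ge D$. Expanding $U$ to first order and using (4.1),
$$\|q_{B_0}U\Omega\|\le\Big\|q_{B_0}\Big(1-\sum_{d(B,B_0)\le D'}o_B\Big)\Omega\Big\|+C\eta^2.$$
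Consider a joint eigenspace of the $q_B$ with $d(B,B_0)\le D+D'$, on which $q_{B_0}=1$. If the set $\{B:q_B=1\}$ has diameter at most $D$, then $o_B=1$ exactly for its first element, and the bracket vanishes. The other eigenspaces are controlled by (4.2). Hence $\|q_{B_0}U\Omega\|\le Cr^4\varepsilon^{4/3}$.

*Step 3: iteration.* Let $\rho(\varepsilon)$ be the least integer with $T(\rho)\le\varepsilon^4$, so that $\rho(\varepsilon)=\varepsilon^{-o(1)}$. With a large integer constant $C_1$, put
$$\varepsilon_n=\ell^{-1000(5/4)^n},\qquad r_n=C_1^n\big(\ell^9+\rho(\varepsilon_n)\big).$$
For large $\ell$, the initial error is at most $\varepsilon_0$, and $Cr_n^4\le\varepsilon_n^{-1/12}$ for all $n$. Step 2 therefore passes from $(\varepsilon_n,r_n)$ to $(\varepsilon_{n+1},r_{n+1})$.

The gates of the $n$-th circuit have range $Cr_n=\varepsilon_n^{-o(1)}$ and generators of norm at most $\varepsilon_n^{1/2}$. Run this circuit, with continuous switching, in a time interval of length $2^{-n-1}$. Since $2^nr_n^k\varepsilon_n^{1/2}\to0$ for every $k$, the concatenation is a symmetric evolution. In its final state every $1-P_A$ has expectation zero. ∎

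## 5. Proof of Theorem 2.4

### 5.1. The commutator of two dressed charges

For bounded real $f,g$ define
$$m_x(f,g)=i\big[Q(f)-\tfrac12J(f),J_x(g)\big]-i\big[Q(g)-\tfrac12J(g),J_x(f)\big].$$
Telescoping over dyadic balls shows that $m_x$ is localized at $x$, and that $\|m_x(f,g)\|=O(r^{-\infty})$ if $f$ is constant on $B_r(x)$. By antisymmetry and bilinearity, this bound also holds if some nontrivial linear combination of $f$ and $g$ is constant there. For an algebraic dressing both statements hold with $O(r^{-6})$, since $J_x(f)$ has exponent $8$ and the commutator costs a factor $r^2$.

A *quadrant function* at $c$ is a function that is constant on each of the four quadrants with apex $c$. A ball that does not contain $c$ meets at most two quadrants. Therefore $M(f,g)=\sum_xm_x(f,g)$ converges in norm for two quadrant functions at $c$. It is a limit of sums of commutators, so the tracial state vanishes on it.

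For finitely supported functions, $\sum_xm_x(f,g)=-i[K(f),K(g)]$. Let $f_n,g_n$ be the truncations of $f,g$ to growing balls. Dominated convergence gives, for local $O$,
$$[M(f,g),O]=\lim_n\big[-i[K(f_n),K(g_n)],O\big].\tag{5.1}$$
Thus $M(f,g)$ preserves the pure state $\omega$, and so
$$M(f,g)\Omega=s(f,g)\Omega,\qquad s(f,g):=\sum_x\omega(m_x(f,g)).$$

**Lemma 5.1.**

1. *$\sigma(\omega)=2\pi s(\theta_c',\theta_c)$. This number is independent of $c$ and of the dressing, algebraic or not.*
2. *$\sigma$ is additive under stacking. If $\alpha$ is a symmetric evolution, then $\omega\circ\alpha^{-1}$ has a dressing with charges $\alpha(K_y)$, and it has the same $\sigma$.*
3. *If $\sigma(\omega)=0$, then $M(f,g)\Omega=0$ for all quadrant functions with a common apex.*

*Proof.* (1) We have $\omega([J(f),O])=\omega([Q(f),O])$. Inserting this into $\omega(m_x)$ gives the formula. It also shows that the dressing can be changed in one slot of (2.3) at a time without changing the sum.

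If $f$ is finitely supported, then $s(f,g)=\lim_n\omega(-i[K(f),K(g_n)])=0$. Now let $f$ be the indicator of a strip and $g$ that of a transverse half-plane. Deleting the part of $f$ in a large ball does not change $s(f,g)$, and it makes $\sum_x\|m_x(f,g)\|$ arbitrarily small. So $s(f,g)=0$, and $\sigma$ does not depend on $c$.

(2) The sum of two dressings is a dressing of the stack, which gives additivity. If $\partial_t\alpha_t(O)=\alpha_t(i[G(t),O])$, the required dressing is
$$J'_{xy}=\alpha(J_{xy})-\int_0^1\alpha_t(i[G_x(t),Q_y])\,dt.$$
By (5.1), $M'-\alpha(M)$ is central, hence scalar. Its trace vanishes, so $M'=\alpha(M)$.

(3) Let $\chi_1,\dots,\chi_4$ be the indicators of the quadrants, in cyclic order. The deletion argument in (1) gives $s(\chi_1,\chi_3)=s(\chi_2,\chi_4)=0$. Since $s(\chi_j,1)=0$, the four numbers $s(\chi_j,\chi_{j+1})$ are equal. Twice their common value is $s(\chi_1+\chi_4,\chi_1+\chi_2)=\sigma/2\pi$. ∎

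### 5.2. Flux insertion

Write $\theta=\theta_c$ and split $J(\theta)=J^++J^-$, according to whether $x$ lies to the right or to the left of $c$. Since $\gamma_{2\pi\theta}=\mathrm{id}$,
$$F_{c,2\pi}=\operatorname{Ad}e^{-2\pi iG},\qquad G=Q(\theta)-J^+=K(\theta)+J^-.\tag{5.2}$$

**Lemma 5.2.**

1. *On $B_{|x-c|/8}(x)$, the states $\omega_c$ and $\omega$ differ by $O(|x-c|^{-\infty})$ in norm.*
2. *The states $\omega_c$ obtained from two dressings differ by an even unitary localized at $c$. In particular, Definition 2.3 does not depend on the dressing.*

*Proof.* (1) On $B_{|x-c|/4}(x)$, the interaction $G$ agrees up to $O(|x-c|^{-\infty})$ with either $Q(\theta)$ or $K(\theta)$. At time $2\pi$ both leave $\omega$ unchanged. Apply Lemma A.1.

(2) For a second dressing $J'$, put $E_x=J_x(\theta)-J'_x(\theta)$. Then $G'=G+E^+$, and $E=E^++E^-$ preserves $\omega$. The interaction $(\tilde h_y)$ generates the same dynamics as $(h_y)$, so it may be used in (2.2). Applying that identity to each $E_x$ and regrouping gives
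$$E^+=\sum_{x\text{ right}}\widetilde E_x+\sum_{y\text{ right}}\mathcal I(i[\tilde h_y,E])+Y,$$
$$Y=\Big(\sum_{x\text{ right},\,y\text{ left}}-\sum_{x\text{ left},\,y\text{ right}}\Big)\mathcal I(i[\tilde h_y,E_x]).$$
The operator $Y$ is localized at $c$, and all the other terms preserve $\omega$. So, with $K=K(\theta)$, the interaction $K''=K+E^+-Y$ preserves $\omega$, and $G'=K''+J^-+Y$.

The two flux states are therefore produced from $\omega$ by $e^{-isG}e^{isK}$ and by $e^{-isG'}e^{isK''}$, at $s=2\pi$. The generators of these evolutions are $e^{-isK}J^-e^{isK}$ and $e^{-isK''}(J^-+Y)e^{isK''}$. Now $J^-$ is concentrated near the left half-line and $K''-K$ near the right one. By Lemma A.1 the two generators differ by an operator localized at $c$. Hence the evolutions differ by a unitary localized at $c$. ∎

*Proof of Theorem 2.4.* A dressing of $\omega$ is also one of $\omega\otimes\omega_{\rm at}$. By the two lemmas we may therefore absorb $\omega_{\rm at}$ into $\omega$ and compute with the given dressing.

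If the $K_y$ commute, (5.1) shows that $M(\theta'_c,\theta_c)$ is scalar. Its trace is zero, so $\sigma=0$.

If they also have integer spectrum, then both $Q(\theta)$ and $K(\theta)$ generate the identity at time $2\pi$. As in Lemma 5.2(1), $F=F_{c,2\pi}$ then moves the unitaries at site $x$ by $O(|x-c|^{-\infty})$.

Let $X$ be a finite set outside $B_r(c)$. Let $\mathcal G$ be the compact group generated by the on-site unitaries of definite parity in $X$, and put $y=\int_{\mathcal G}F(U)U^*dU$. Then $\|y-1\|=O(r^{-\infty})$, uniformly in $X$. Moreover $F(O)y=yO$ on $\mathcal G$, hence on its span $\mathcal A_X$. So $\|F(O)-O\|\le2\|y-1\|\,\|O\|$, and the flux quanta are local. ∎

## 6. Approximation by gauge-covariant families

From now on $\sigma(\omega)=0$ and $\omega$ has local flux quanta. The sign $\approx$ means equality up to $O(\ell^{-\infty})$ in norm, uniformly in position. All gauge fields and gauge functions below are bounded by a fixed constant and supported in a ball of radius $\ell^{10}$. Thus only polynomially many such errors are ever added.

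### 6.1. Parallel transport

Divide each cell into four *tiles* of side $\ell$. A *corner* is a corner of a tile, and a *core* is a corner of a cell. A *field* is a real antisymmetric function $a(T,T')$ on pairs of adjacent tiles, thought of as living on their common side. For $f$ constant on tiles, $df(T,T')=f(T')-f(T)$.

Let $\mathcal V$ be the space of finitely supported fields with the following two properties.

* At a corner $c$ that is not a core, $a=df_c$ on the four sides meeting at $c$, for some quadrant function $f_c$.
* At a core $c$, the field vanishes on these sides except the one to the right of $c$. Its value there, from the lower tile to the upper one, is the *flux* $b_c$. We put $f_c=b_c\theta_c$.

Let $a,a'\in\mathcal V$ and let $c$ be a corner nearest to the site $x$. Define
$$\mathcal J_x^a(a')=\gamma_{f_c}\big(J_x(f'_c)\big),$$
except that $\mathcal J_x^a(a')=0$ when $c$ is a core and $x_1<c_1$. Additive constants in $f_c,f_c'$ play no role. The finite sum $\mathcal J^a(a')=\sum_x\mathcal J_x^a(a')$ is linear in $a'$, and $\mathcal J^{a+2\pi n}=\mathcal J^a$ for integer-valued $n\in\mathcal V$. Define neutral unitaries $W(a)$ and vectors $\psi(a)$ by
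$$\partial_sW(sa)=i\mathcal J^{sa}(a)W(sa),\qquad W(0)=1,\qquad\psi(a)=W(a)\Omega.$$

The prescriptions at neighbouring corners match. Suppose $x\in B_{3\ell/4}(c)$ is assigned to another corner. Then $B_{\ell/5}(x)$ meets at most one side of a tile, and both prescriptions are determined up to $\approx$ by the values of $a,a'$ on that side. So on $B_{3\ell/4}(c)$ we may use the prescription of $c$ throughout.

The generator $\gamma_{sf}(J(f))$ integrates to $e^{iQ(f)}e^{-iK(f)}$. Lemma A.1 therefore gives, for $O\in\mathcal A_{B_{2\ell/3}(c)}$ with $\|O\|\le1$,
$$\langle\psi(a),O\psi(a)\rangle\approx\omega(\gamma_{-f_c}(O))\quad\text{if $c$ is not a core},\tag{6.1}$$
$$(\operatorname{Ad}W(a))^{\pm1}(O)\approx F_{c,b_c}^{\pm1}(O)\quad\text{if $c$ is a core}.\tag{6.2}$$

**Lemma 6.1.** *Let $a,a',n\in\mathcal V$, with $n$ integer-valued. Let $f$ be finitely supported and constant on the union of the four tiles around each core. Then*
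$$\partial_{a'}\psi(a)\approx i\mathcal J^a(a')\psi(a),\qquad\mathcal J^a(df)\psi(a)\approx(Q(f)-\kappa(f))\psi(a).\tag{6.3}$$
*Consequently*
$$\psi(a+df)\approx e^{i(Q(f)-\kappa(f))}\psi(a),\qquad\psi(a+2\pi n)\approx W(a)\psi(2\pi n).\tag{6.4}$$

*Proof.* Consider the curvature
$$\mathcal R^a(a',a'')=\partial_{a'}\mathcal J^a(a'')-\partial_{a''}\mathcal J^a(a')-i[\mathcal J^a(a'),\mathcal J^a(a'')].$$
It is the sum over $x$ of $\partial_{a'}\mathcal J_x^a(a'')-\frac i2[\mathcal J^a(a'),\mathcal J_x^a(a'')]$, minus the same expression with $a'$ and $a''$ exchanged.

For sites assigned to a core, this is up to $\approx$ an antisymmetric bilinear function of the two numbers $b_c',b_c''$, so it vanishes. For sites assigned to another corner it is $\approx\gamma_{f_c}(m_x(f_c',f_c''))$. These terms add up to $\gamma_{f_c}(M(f'_c,f''_c))$, up to $\approx$. By (6.1) and Lemma 5.1(3),
$$\|\gamma_{f_c}(M)\psi(a)\|^2\approx\omega(M^2)=0.$$
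Hence $\mathcal R^a(a',a'')\psi(a)\approx0$. This is where $\sigma=0$ is used.

Put $\xi(s)=s\big((\partial_{a'}\psi)(sa)-i\mathcal J^{sa}(a')\psi(sa)\big)$. Differentiating the equation for $\psi(s(a+ta'))$ at $t=0$ gives
$$\partial_s\xi=i\mathcal J^{sa}(a)\xi-is\,\mathcal R^{sa}(a,a')\psi(sa).$$
Since $\xi(0)=0$, we get $\xi(1)\approx0$.

Next, $df\in\mathcal V$, $\mathcal J^0(df)\approx J(f)$, and $\partial_{df}\mathcal J^a(a')\approx i[Q(f),\mathcal J^a(a')]$. Near a core, both sides of the last relation vanish up to $\approx$, by neutrality. Therefore $\zeta(s)=(Q(f)-\kappa(f)-\mathcal J^{sa}(df))\psi(sa)$ satisfies
$$\partial_s\zeta\approx i\mathcal J^{sa}(a)\zeta-\mathcal R^{sa}(a,df)\psi(sa),\qquad\zeta(0)\approx0.$$
This proves (6.3). To obtain (6.4), integrate along $s\mapsto a+s\,df$ and $s\mapsto2\pi n+sa$. ∎

### 6.2. Removing a flux quantum

**Lemma 6.2.** *For large $\ell$ there are neutral unitaries $u_c\in\mathcal A_{B_{\ell/10}(c)}$, one for each core, with the following property. Put $\bar u_c=F_{c,-2\pi}(u_c^*)$. If $n\in\mathcal V$ is integer-valued, with flux $1$ at $c$, flux $-1$ at $c'$ and no other flux, then*
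$$\psi(2\pi n)\approx\lambda_n\,u_c\bar u_{c'}\Omega,\qquad|\lambda_n|=1.\tag{6.5}$$

*Proof.* Let $X=B_{\ell/10}(c)$ and write $\mathcal A=\mathcal A_X\otimes\mathcal C$, with $\mathcal C$ the relative commutant. The even part of $\mathcal C$ is supported outside $X$, so $\varepsilon:=\|(\omega_c-\omega)|_{\mathcal C}\|\approx0$. Since $\mathcal A_X$ is a matrix algebra, inequivalent pure states would have $\varepsilon=2$. Thus $\omega_c$ is given by a vector $\Omega_c$ in the GNS space $\mathcal H_X\otimes\mathcal H'$ of $\omega$.

Let $Y=\operatorname{Tr}_{\mathcal H'}|\Omega_c\rangle\langle\Omega|$. By Uhlmann's theorem [Uh], $\|Y\|_1$ is the fidelity of the two reduced states on $\mathcal H'$, which is at least $1-\varepsilon/2$ [FG]. The partial isometry in the polar decomposition $Y=u_c|Y|$ therefore satisfies
$$u_c\Omega\approx\Omega_c,\qquad u_c^*\Omega_c\approx\Omega.\tag{6.6}$$
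Both states are even and symmetric, so both vectors are eigenvectors of the unitaries implementing these symmetries. Hence $Y$ and $u_c$ have a definite parity and a definite charge $k_c\in\mathbb Z$.

*Proof of (6.5).* Put $O=\bar u_{c'}^*u_c^*W(2\pi n)$. By (6.2) and (6.6), the projections $u_cu_c^*$ and $\bar u_{c'}\bar u_{c'}^*$ fix $\psi(2\pi n)$ up to $\approx$. So $O^*O\Omega\approx\Omega$.

Apply (6.1), or (6.2) and (6.6), at the corner nearest to a site $x$. This gives $\omega(O^*h_xO)\approx\omega(h_x)$, hence $\omega(O^*[h_x,O])\approx0$. Far from the support of $n$, the commutators $[h_x,O]$ decay rapidly with the distance. So the left side of (2.1) is $\approx0$, and $O\Omega\approx\lambda_n\Omega$. This is (6.5).

*The charge is zero.* Let $f$ be the indicator of the four tiles around $c$. Since $\mathcal J^{2\pi n}=\mathcal J^0$, (6.3) gives $K(f)\psi(2\pi n)\approx\kappa(f)\psi(2\pi n)$. On the other hand, $[K(f),u_c]\approx k_cu_c$ and $[K(f),\bar u_{c'}]\approx0$. By (6.5), $k_c\approx0$, so $k_c=0$.

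*The parity is even.* Since $W$ is even, (6.5) shows that all $u_c$ have the same parity. Let $n,n'$ join $c$ to two different neighbouring cores $c',c''$. By (6.4), $W(2\pi n)\psi(2\pi n')\approx W(2\pi n')\psi(2\pi n)$. By (6.2) and (6.5) this reads
$$F_{c,2\pi}(u_c)\,\bar u_{c''}u_c\bar u_{c'}\Omega\approx F_{c,2\pi}(u_c)\,\bar u_{c'}u_c\bar u_{c''}\Omega.$$
Both sides have norm $\approx1$. If the operators were odd, the two sides would be opposite.

So $u_c$ is neutral. Extend it to a unitary within each sector of charge and parity. This preserves (6.6), and hence (6.5). ∎

Using the principal logarithm, define
$$D_c(b)=u_c^{-b/2\pi}\quad(0\le b\le2\pi),\qquad D_c(b+2\pi)=D_c(b)F_{c,b}(u_c^*)\quad(b\in\mathbb R).$$
For bounded $b$, this path of neutral unitaries is $C\ell^2$-Lipschitz and is supported in $B_{\ell/5}(c)$ up to $\approx$. We replace it by the unitary part of its conditional expectation on that ball, so the recursion and the Lipschitz bound hold up to $\approx$. Put
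$$\chi(a)=\prod_cD_c(b_c)\,\psi(a).$$

For $n$ as in Lemma 6.2, formulas (6.2), (6.4) and (6.5) give
$$\psi(a+2\pi n)\approx\lambda_nF_{c,b_c}(u_c)\,F_{c',b_{c'}-2\pi}(u_{c'}^*)\,\psi(a).$$
The recursion for $D$ cancels these two operators. Moreover, $D_c$ commutes with $Q(f)$ for $f$ as in Lemma 6.1. Hence
$$\chi(a+2\pi n)\approx\lambda_n\chi(a),\qquad\chi(a+df)\approx e^{i(Q(f)-\kappa(f))}\chi(a).\tag{6.7}$$

### 6.3. Gauge fields between cells

Orient each pair $e$ of adjacent cells, from a tail to a head. Regard real numbers $\varphi=(\varphi_e)$ as a field that vanishes inside the cells.

On the four tiles around each core there is a unique tile-wise constant function $g_\varphi$ with two properties: it is zero on the upper right tile, and $\varphi-dg_\varphi$ vanishes on the three sides other than the right one. These groups of four tiles partition the plane. Thus $a(\varphi)=\varphi-dg_\varphi$ belongs to $\mathcal V$. Both $g_\varphi$ and $a(\varphi)$ are local linear functions of $\varphi$ with integer coefficients.

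**Proposition 6.3.** *There are numbers $p_e\in[0,1)$ and integers $q_A=O(\ell^2)$ such that the vectors*
$$\Xi(\varphi)=e^{-i\sum_ep_e\varphi_e}\,e^{iQ(g_\varphi)}\prod_cD_c(b_c)\;W(a(\varphi))\,\Omega\tag{6.8}$$
*satisfy, for $|t|\le2\pi$:*

1. $\Xi(\varphi+2\pi1_e)\approx\Xi(\varphi)$;
2. $\Xi(\varphi+t\,d1_A)\approx e^{it(Q(1_A)-q_A)}\Xi(\varphi)$;
3. $\|\Xi(\varphi+t1_e)-\Xi(\varphi)\|\le C\ell^2|t|+O(\ell^{-\infty})$.

*Proof.* (1) The integer field $n=a(1_e)$ has fluxes $\pm1$ at the two ends of the side $e$, and $e^{2\pi iQ(g_{1_e})}=1$. Choose $e^{2\pi ip_e}=\lambda_n$ and use (6.7).

(2) The function $f=1_A-g_{d1_A}$ is constant around each core, and $a(d1_A)=df$. So (6.7) gives the claim with the real number $q_A=\kappa(f)+\sum_ep_e(d1_A)_e$. At $t=2\pi$, part (1) shows that $e^{2\pi iq_A}\approx1$. We may therefore replace $q_A$ by the nearest integer.

(3) This follows from (6.3) and the Lipschitz bound on $D_c$, since $\mathcal J^a(a(1_e))$ and $Q(g_{1_e})$ have norm at most $C\ell^2$. ∎

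## 7. Proof of Theorem 2.5

Fix an odd integer $L\ge e^\ell$. For each $e$, add two ancillas at adjacent sites, one in each of the two cells. Each has charge levels $k$ with $|k|<L/2$, counted from its initial level. It can be a spin, or $L-1$ electron orbitals of which half are initially filled. The initial levels define the atomic state $\omega_\ell$.

Let $|k\rangle$ be a product vector with charge $k$ at the tail of $e$ and $-k$ at its head. These $L$ vectors have the same total charge and parity, so every operator on their span is neutral. For $\varphi_e\in\frac{2\pi}L\{0,\dots,L-1\}$ put
$$|\varphi_e\rangle=L^{-1/2}\sum_ke^{-ik\varphi_e}|k\rangle.$$
The initial vector $|k=0\rangle$ is the uniform superposition of the $|\varphi_e\rangle$. Let $\hat k_e$ and $\hat\varphi_e$ be the operators with these two eigenbases, extended by zero on the orthogonal complement.

Replace each $\varphi_e$ by $\hat\varphi_e$ in the generators of the four factors of (6.8), using a logarithm of norm at most $\pi$ for $D_c$. Running the four generators in turn defines a symmetric evolution $\beta_\ell$. Each term is block diagonal in boundedly many commuting operators $\hat\varphi_e$, which lie within distance $C\ell$. Its blocks have uniformly bounded norms and tails. So (A.1) holds with $\rho_0=C\ell$ and constants independent of $\ell$ and $L$.

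Let $G_A$ be the total charge in the cell $A$, minus $q_A$ and minus the initial charge of its ancillas. Let $P_A$ project onto $G_A=0$. On the span of the vectors $|k\rangle$,
$$G_A=Q(1_A)-q_A-\sum_e(d1_A)_e\,\hat k_e.$$

Fix $A$. By Lemma A.1, the expectation of $P_A$ in the evolved state changes by $O(\ell^{-\infty})$ if we set $\hat\varphi_e=0$ outside the finite set $E$ of pairs within distance $2\ell^9$ of $A$. The evolved state is then given by the vector
$$\Phi=L^{-|E|/2}\sum_\varphi\Xi(\varphi)\otimes|\varphi\rangle.$$

For $t\in\frac{2\pi}L\{0,\dots,L-1\}$, the ancilla part of $e^{itG_A}$ shifts $\varphi$ by $t\,d1_A$ modulo $2\pi$. Parts (1) and (2) of Proposition 6.3 give $e^{itG_A}\Phi\approx\Phi$. The error does not depend on $L$, because the $|\varphi\rangle$ are orthonormal. Averaging over $t$,
$$\mathbf 1[G_A\in L\mathbb Z]\,\Phi\approx\Phi.$$

Similarly, parts (1) and (3) give
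$$\|(e^{-2\pi i\hat k_e/L}-1)\Phi\|\le C\ell^2/L+O(\ell^{-\infty}),$$
so $\mathbf 1[|\hat k_e|>L/10]\,\Phi\approx0$. If $|k_e|\le L/10$ on the four sides of $A$, then $|G_A|\le C\ell^2+2L/5<L$. In that case $G_A\in L\mathbb Z$ forces $G_A=0$. We conclude that $P_A\Phi\approx\Phi$, uniformly in $A$.

Proposition 4.1 now provides, for one large $\ell$, a symmetric evolution after which the charge of every cell is exactly sharp.

Finally, add at one site of each cell a copy of the whole cell, prepared in an atomic state. Exchange the cell with its copy by the graded swap, which is neutral. Now every site has a sharp charge. Let $\alpha$ be the total evolution. The frozen state has the dressing $J=0$, so by Lemma 5.1(2) the $\alpha(Q_y)$ are Wannier charges. ∎

## Appendix A. Propagation estimates

**Lemma A.1.** *Suppose that a time-dependent interaction satisfies*
$$\|G_x\|\le C_0,\qquad\|G_x-\mathbb E_{B_\rho(x)}G_x\|\le C_k\rho^{-k}\quad\text{for all }k\text{ and all }\rho\ge\rho_0\ge1.\tag{A.1}$$
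*Let $r\ge\rho_0^8$, $|t|\le r^{1/8}$ and $O\in\mathcal A_X$. Up to an error $|X|\,\|O\|\,O(r^{-\infty})$, the operator $O$ evolved for time $t$ is supported within distance $r$ of $X$, and depends only on the terms $G_x$ within that distance. Changing each of these terms by at most $\eta$ changes it by at most a further $C|X|r^3\eta\|O\|$. The constants depend only on the $C_k$, and not on the on-site dimensions.*

*Proof.* Truncate each $G_x$ at radius $\rho=r^{1/8}$. Each truncated term overlaps at most $C\rho^2$ others. The finite-range Lieb–Robinson bound (see [NSY] for fermions) shows that deleting the terms farther than $r/2$ from $X$ costs at most
$$C|X|\,\|O\|\,r^3\exp\big(C\rho^2|t|-r/(C\rho)\big).$$
The remaining evolution keeps $O$ in a set of at most $C|X|r^2$ sites. By Duhamel's formula, restoring the tails costs $|t|\,|X|\,r^2\|O\|\,O(\rho^{-\infty})$. The claim about changing the terms is Duhamel's formula for the finite Hamiltonian. ∎

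## References

* [AKY] A. Artymowicz, A. Kapustin, B. Yang, *A mathematical theory of topological invariants of quantum lattice systems*, arXiv:2410.19287.
* [BBDF] S. Bachmann, A. Bols, W. De Roeck, M. Fraas, *A many-body index for quantum charge transport*, Commun. Math. Phys. 375 (2020).
* [BDDC] A. Bols, W. De Roeck, M. De Wilde, B. de O. Carvalho, *A complete classification of 2d symmetry protected states with symmetric entanglers*, preprint (2026).
* [Bo] A. Bols, *Localization dichotomy for Hall insulators on the lattice*, arXiv:2610.08278.
* [CGLW] X. Chen, Z.-C. Gu, Z.-X. Liu, X.-G. Wen, *Symmetry protected topological orders and the group cohomology of their symmetry group*, Phys. Rev. B 87 (2013).
* [FG] C. Fuchs, J. van de Graaf, *Cryptographic distinguishability measures for quantum-mechanical states*, IEEE Trans. Inf. Theory 45 (1999).
* [H+] J. Haegeman, K. Van Acoleyen, N. Schuch, J. I. Cirac, F. Verstraete, *Gauging quantum states*, Phys. Rev. X 5 (2015).
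* [HM] M. Hastings, S. Michalakis, *Quantization of Hall conductance for interacting electrons on a torus*, Commun. Math. Phys. 334 (2015).
* [HW] M. Hastings, X.-G. Wen, *Quasiadiabatic continuation of quantum states*, Phys. Rev. B 72 (2005).
* [KF] A. Kapustin, L. Fidkowski, *Local commuting projector Hamiltonians and the quantum Hall effect*, Commun. Math. Phys. 373 (2020).
* [Ko] W. Kohn, *Theory of the insulating state*, Phys. Rev. 133 (1964).
* [KS] A. Kapustin, N. Sopenko, *Hall conductance and the statistics of flux insertions in gapped interacting lattice systems*, J. Math. Phys. 61 (2020).
* [KSY] A. Kapustin, N. Sopenko, B. Yang, *A classification of invertible phases of bosonic quantum lattice systems in one dimension*, J. Math. Phys. 62 (2021).
* [La] R. Laughlin, *Quantized Hall conductivity in two dimensions*, Phys. Rev. B 23 (1981).
* [LS] J. Lu, K. Stubbs, *Algebraic localization of Wannier functions implies Chern triviality in non-periodic insulators*, Ann. Henri Poincaré 25 (2024).
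* [LV] Y.-M. Lu, A. Vishwanath, *Theory and classification of interacting integer topological phases in two dimensions*, Phys. Rev. B 86 (2012).
* [MMP] G. Marcelli, M. Moscolari, G. Panati, *Localization of generalized Wannier bases implies Chern triviality in non-periodic insulators*, Ann. Henri Poincaré 24 (2023).
* [MPPT] D. Monaco, G. Panati, A. Pisante, S. Teufel, *Optimal decay of Wannier functions in Chern and Quantum Hall insulators*, Commun. Math. Phys. 359 (2018); arXiv:1612.09552.
* [NSY] B. Nachtergaele, R. Sims, A. Young, *Lieb–Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems*, Contemp. Math. 717 (2018).
* [Og] Y. Ogata, *An $H^3(G,\mathbb T)$-valued index of symmetry-protected topological phases with on-site finite group symmetry for two-dimensional quantum spin systems*, Forum Math. Pi 9 (2021).
* [Pa] G. Panati, *Triviality of Bloch and Bloch–Dirac bundles*, Ann. Henri Poincaré 8 (2007).
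* [So] N. Sopenko, *An index for two-dimensional SPT states*, J. Math. Phys. 62 (2021).
* [SS] S. Seifnashri, W. Shirley, *Disentangling anomaly-free symmetries of quantum spin chains*, arXiv:2503.09717.
* [Th] D. Thouless, *Wannier functions for magnetic sub-bands*, J. Phys. C 17 (1984).
* [Uh] A. Uhlmann, *The "transition probability" in the state space of a \*-algebra*, Rep. Math. Phys. 9 (1976).
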